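# Anosov flows on fractional Dehn surgeries on the figure-eight knot

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M(r)$ be the result of $r$-surgery on the figure-eight knot. The main theorem of Yu [Yu] states that $M(r)$ carries exactly one Anosov flow if $r\in\mathbb Z$, and none otherwise. **The second assertion is false, so the theorem cannot be proved as stated.** We give a short construction of an Anosov flow on $M(q/p)$ whenever $q$ divides $p-1$, for instance on $M(1/2)$. We then use known results of contact topology to show that, when $4\nmid q$, this condition is also necessary, and the flow is unique on the hyperbolic integer surgeries.

## 1. Introduction

The flow of a smooth nonsingular vector field $X$ on a closed $3$-manifold $M$ is *Anosov* if there is an invariant splitting $TM=E^s\oplus\mathbb RX\oplus E^u$ with $E^s$ exponentially contracted and $E^u$ exponentially expanded. It is *coorientable* if $E^s$ and $E^u$ are orientable. Two flows are *orbit equivalent* if a homeomorphism takes the orbits of one to those of the other.

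Plante [Pl] classified Anosov flows on torus bundles, and Ghys [Gh] on circle bundles. Goodman [Goo] found the first examples on hyperbolic manifolds, in the following family.

**Definition 1.1.** Let $N$ be the exterior of the figure-eight knot, with meridian $\mu$ and longitude $\lambda$. For $r=q/p$ in lowest terms with $p\ge1$, let $M(r)$ be the filling of $N$ along $q\mu+p\lambda$. Let $K$ be the core of the filling.

The group $H_1(M(r))=\mathbb Z/q$ is generated by $[K]$. The knot is amphichiral, so $M(-r)=-M(r)$. By Thurston [Thu], $M(r)$ is hyperbolic unless $r\in\{0,\pm1,\dots,\pm4\}$. For $r\in\mathbb Z$, Goodman built a coorientable Anosov flow $X^r$ on $M(r)$. Theorem 1.2 of [Yu] asserts:

- **(Y1)** if $r\in\mathbb Z$, then $X^r$ is the only Anosov flow on $M(r)$ up to orbit equivalence;
- **(Y2)** if $r\notin\mathbb Z$, then $M(r)$ has no Anosov flow.

### 1.1 Main results

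**Theorem 1.2.** *For all integers $j\ge1$ and $k\ge0$, the manifolds $M\big(\pm\frac{j}{jk+1}\big)$ carry coorientable Anosov flows. In particular $M(1/2)$ does, and (Y2) is false.*

We know of no earlier counterexample. The next theorem is what we can prove in place of (Y1) and (Y2).

**Theorem 1.3.** *Let $r=q/p$ be as in Definition 1.1.*

1. *$M(r)$ carries a coorientable Anosov flow if and only if $q$ divides $p-1$.*
2. *If $r\in\mathbb Z$ and $|r|\ge5$, every coorientable Anosov flow on $M(r)$ is orbit equivalent to $X^r$.*
3. *If $4\nmid q$, every Anosov flow on $M(r)$ is coorientable.*

**Remark 1.4.** Theorem 1.2 needs only Goodman's surgery and elementary surgery calculus. Theorem 1.3 is not elementary: it uses the classification of Conway and Min [CM], and item 2 also uses a preprint of Bowden and Colin [BC]. We do not exclude non-coorientable flows when $4\mid q$. We prove no uniqueness statement for $|r|\le4$ or for $r\notin\mathbb Z$.

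The principal corollary of [Yu] survives with a smaller set of slopes.

**Corollary 1.5.** *If $r\notin\mathbb Z$, $|r|>1$ and $4\nmid q$, then the hyperbolic manifold $M(r)$ has a taut foliation but no Anosov flow.*

**Remark 1.6.** In [Yu], both assertions come from one case analysis of Schwider's branched surfaces, so the counterexample also affects the proof of (Y1) given there. We have not located the error with certainty. One step we could not justify is in §3.1.2 of the arXiv version, where the part of the branched surface $B_2$ in the filling solid torus is taken to be a single disc. This forces the two complementary discs of the boundary train track to lie in the same gap between meridian discs. Lemma 6.3 there, which is used to rule out $B_2$, depends on it. Nothing below uses this remark.

### 1.2 A brief account of the proofs

For Theorem 1.2 we do surgery on a link in $T^3$ and read the result through two torus fibrations. The first shows a Goodman surgery on a suspension flow. The second shows a filling of a once-punctured torus bundle, which we can arrange to be $N$.

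With three link components, this is the classical symmetry of the Borromean rings. Our torus maps are of Penner's type [Pen]. The closest constructions we know are in the work on genus one Birkhoff sections by Dehornoy and Shannon [DS] and Tsang [Ts].

For Theorem 1.3 we compare the contact structures of an Anosov flow with the list in [CM]. That list was used earlier to obstruct flows on some $M(r)$ in [No]. Congruences like ours occur in Hu's work on Euler classes of taut foliations [Hu]. The idea of counting flows by counting contact structures is from [BC].

### 1.3 Outline of the article

Section 2 recalls facts about surgery, Section 3 describes the two fibrations, and Section 4 proves Theorem 1.2. Section 5 prepares the contact topology, and Section 6 proves Theorem 1.3.

## 2. Surgery and once-punctured torus bundles

All manifolds are oriented. For a framed knot with meridian $m$ and framing curve $t$, oriented in the usual way, $u/v$-surgery is the filling along $um+vt$.

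**Theorem 2.1** (Goodman [Goo]; see also Fried [Fri] and Shannon [Sha]). *Take finitely many periodic orbits $C_i$ of the suspension flow of a matrix in $SL(2,\mathbb Z)$ of trace greater than $2$. Frame them by their weak unstable leaves. For any integers $n_i$, the manifold obtained by $-1/n_i$-surgery on each $C_i$ carries a coorientable Anosov flow.*

The mapping torus of $\phi:F\to F$ is $F\times[0,1]/(x,1)\sim(\phi(x),0)$. We write $\tau_c$ for the right-handed Dehn twist along $c$. Let $S$ be a torus with an open disc removed. Let $a,c\subset S$ be simple closed curves crossing once, and let $\delta$ be the right-handed twist along a curve parallel to $\partial S$. We use three standard facts.

- **(F1)** Surgery with coefficient $-1/n$ on a curve $c$ in a fibre, framed by the fibre, amounts to cutting along that fibre and regluing by $\tau_c^n$.
- **(F2)** In the mapping class group of $S$ relative to $\partial S$, we have $\tau_a\tau_c\tau_a=\tau_c\tau_a\tau_c$ and $(\tau_a\tau_c)^6=\delta$. The element $\delta$ is central.
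- **(F3)** The open books $(S,\tau_a\tau_c^{-1})$ and $(S,\tau_a\tau_c)$ are $S^3$. Their bindings are the figure-eight knot and the right-handed trefoil respectively.

Let $w$ be a mapping class of $S$ relative to $\partial S$, extended by the identity over the missing disc. The centre of this disc traces a knot, with a product framing, in the closed mapping torus. Let $W(w,\rho)$ be the result of $\rho$-surgery on this knot. It depends only on $\rho$ and the conjugacy class of $w$.

**Lemma 2.2.**

1. *$W(\delta w,\rho)\cong W(w,\rho+1)$.*
2. *$W(w,\rho)$ is the result of $-1/\rho$-surgery on the binding of the open book $(S,w)$. In particular, $W(\tau_a\tau_c^{-1},\rho)\cong M(-1/\rho)$.*

*Proof.* (1) By (F1), inserting $\delta$ is a $-1$-surgery on a meridian circle of the knot. Blowing this circle down raises the coefficient of the knot by $1$.

(2) The meridian of the knot is $m=-\partial S$. The binding has longitude $\partial S$ and meridian $t$. So the curve $um+vt=vt-u\,\partial S$ has slope $-v/u$ for the binding. The last statement follows from (F3). ∎

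## 3. Two fibrations of a link exterior

Give $T^3=\mathbb R^3/\mathbb Z^3$ coordinates $(x,y,z)$. Fix $d\ge1$. For $0\le i<d$, consider the pairwise disjoint circles

$$A_i=\Big\{y=\tfrac{i+1/2}{d},\ z=\tfrac13\Big\},\qquad B=\Big\{x=\tfrac12,\ z=\tfrac23\Big\},\qquad C_i=\Big\{x=0,\ y=\tfrac id\Big\}.$$

Frame each circle by a constant normal vector field. All such fields give the same framing, and it is the framing induced by any coordinate torus containing the circle.

Fix integers $j\ge1$ and $n_0,\dots,n_{d-1}$. Let $Y$ be obtained from $T^3$ by surgery with coefficients

$$-1\ \text{ on each }A_i,\qquad +1/j\ \text{ on }B,\qquad -1/n_i\ \text{ on }C_i.$$

### 3.1 The fibration by $z$

**Proposition 3.1.** *The manifold $Y$ is obtained from the suspension of*

$$\psi=\begin{pmatrix}1&0\\ j&1\end{pmatrix}\begin{pmatrix}1&d\\0&1\end{pmatrix}$$

*by $-1/n_i$-surgery on the orbits of the fixed points $P_i=(0,i/d)$, framed by their weak unstable leaves. Hence $Y$ carries a coorientable Anosov flow.*

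*Proof.* The circles $A_i$ and $B$ lie in fibres of $z$. By (F1), surgery on them gives the mapping torus of $\psi_0=G_0\circ F_0$, where

$$F_0(x,y)=(x+f_0(y),\,y),\qquad G_0(x,y)=(x,\,y+g_0(x)).$$

Here $f_0,g_0:\mathbb R\to\mathbb R$ are smooth, nondecreasing and zero near $0$, with

$$f_0(y+1/d)=f_0(y)+1,\qquad g_0(x+1)=g_0(x)+j.$$

Indeed, $F_0$ is the product of the right-handed twists along the $A_i$, and $G_0$ is the $j$-th power of the left-handed twist along $B$. The map $\psi_0$ is the identity near each $P_i$, and $C_i$ becomes the orbit of $P_i$ with its product framing.

For $s\in[0,1]$, put

$$f_s(y)=(1-s)f_0(y)+sdy,\qquad g_s(x)=(1-s)g_0(x)+sjx,$$

and define $\psi_s=G_s\circ F_s$ in the same way. This is an isotopy of $T^2$ from $\psi_0$ to $\psi_1=\psi$. It fixes every $P_i$, because $f_s(i/d)=i$ and $g_s(0)=0$. It therefore identifies the two mapping tori, taking $C_i$ to the periodic orbit through $P_i$.

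It remains to follow the framing. The derivative

$$L_s=D\psi_s(P_i)=\begin{pmatrix}1&0\\ sj&1\end{pmatrix}\begin{pmatrix}1&sd\\0&1\end{pmatrix}$$

maps the open positive quadrant $Q$ into itself. A path $v:[0,1]\to Q$ with $v(0)=L_sv(1)$ frames the orbit of $P_i$ in the mapping torus of $\psi_s$. For each $s$ these paths form a convex set, so they all give one framing. This framing varies continuously with $s$, as one sees from the straight path joining $L_s(1,1)$ to $(1,1)$.

For $s=0$ it is the product framing. For $s=1$ it is the unstable framing, since $\psi$ has positive entries and so has an expanding eigenvector in $Q$. Finally, $\operatorname{tr}\psi=2+jd>2$, so Theorem 2.1 applies. ∎

### 3.2 The fibration by $y$

**Proposition 3.2.** *$Y\cong W(w,1/j)$, where*

$$w=(\tau_a\tau_c^{n_{d-1}})\cdots(\tau_a\tau_c^{n_1})(\tau_a\tau_c^{n_0}).$$

*Proof.* The fibre of $y$ is the $(z,x)$-torus, and $B$ is a section with its product framing. Let $S$ be the fibre with a small disc around $B$ removed.

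Each $A_i$ is a copy of the curve $a=\{z=1/3\}\subset S$ in some fibre, and each $C_i$ is a copy of $c=\{x=0\}\subset S$. These two curves cross once. As $y$ increases, we meet $C_0,A_0,C_1,A_1,\dots$ in this order. By (F1), the surgeries on them change the monodromy from the identity to $w$, and they leave a neighbourhood of $B$ untouched. The remaining surgery, on $B$, gives $W(w,1/j)$ by definition. ∎

## 4. The proof of Theorem 1.2

Take $d=6k+1$, $n_0=-1$, and $n_i=1$ for $i\ge1$. By (F2),

$$w=(\tau_a\tau_c)^{6k}\,\tau_a\tau_c^{-1}=\delta^k\,\tau_a\tau_c^{-1}.$$

Proposition 3.2 and Lemma 2.2 give

$$Y\cong W\Big(\delta^k\tau_a\tau_c^{-1},\frac1j\Big)\cong W\Big(\tau_a\tau_c^{-1},\,k+\frac1j\Big)\cong M\Big(-\frac{j}{jk+1}\Big).$$

By Proposition 3.1, $Y$ carries a coorientable Anosov flow. Reversing the orientation of $Y$ gives the positive slope. ∎

**Remark 4.1** (checks on the signs). If the sign in Lemma 2.2(1) were opposite, the case $j=k=1$ would give an Anosov flow on $S^3$, which is impossible. Also, taking $j=1$ and all $n_i=1$ gives the open book $(S,(\tau_a\tau_c)^{d+6})$. This is the Brieskorn manifold $\Sigma(2,3,d+6)$. It is a compact quotient of $\widetilde{SL}(2,\mathbb R)$ [Mil], and so is independently known to carry an Anosov flow.

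**Remark 4.2** (a small example). The element $(\tau_a\tau_c)^2=\tau_c\tau_a\tau_c^2$ is conjugate to $\tau_a\tau_c^3$, so $\delta=(\tau_a\tau_c^3)^3$. Hence $\delta\tau_a^{-1}\tau_c$ is conjugate to $\tau_a\tau_c^3\tau_a\tau_c^7$. Since $\tau_a^{-1}\tau_c$ is conjugate to $\tau_a\tau_c^{-1}$, we may take $d=2$. Thus $M(-1/2)$ is obtained from the suspension of $\left(\begin{smallmatrix}1&2\\1&3\end{smallmatrix}\right)$ by Goodman surgeries with coefficients $-1/3$ and $-1/7$ on its two fixed points.

## 5. Contact structures on $M(r)$

Contact structures are cooriented, and positive unless we say otherwise. The *conjugate* $\bar\xi$ is $\xi$ with the opposite coorientation.

### 5.1 Known results

**Theorem 5.1** (Mitsumatsu [Mit], Eliashberg–Thurston [ET]; see also [BC, §3]). *A coorientable Anosov flow is tangent to an associated pair of transverse, universally tight contact structures, $\xi_+$ positive and $\xi_-$ negative. Reversing the orientations of both $E^s$ and $E^u$ replaces $\xi_\pm$ by $\bar\xi_\pm$.*

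For rational $s>0$, expand $-1/s=[r_0,\dots,r_m]=r_0-1/(r_1-\cdots)$ with $r_0\le-1$ and $r_i\le-2$ for $i\geq1$. Put

$$\Phi(s)=|r_0(r_1+1)\cdots(r_m+1)|.$$

The expansion for $s+1$ is $[-1,r_0-1,r_1,\dots,r_m]$, so $\Phi(s+1)=\Phi(s)$.

**Theorem 5.2** (Conway–Min [CM, Theorems 1.1 and 1.6]). *Up to isotopy:*

1. *if $r\in[1,4)\cup[5,\infty)$, then $M(r)$ has exactly $2\Phi(r)$ tight contact structures;*
2. *if $r\in(-\infty,-4)\cup[-3,0)$, then $M(r)$ has exactly one universally tight contact structure when $r\in\mathbb Z$, and exactly two otherwise.*

**Theorem 5.3** (Bowden–Colin [BC, Theorem 1.2]). *Two Anosov flows on a closed hyperbolic $3$-manifold are orbit equivalent if their structures $\xi_+$ are isotopic and their structures $\xi_-$ are isotopic.*

We also use the following.

- **(C1)** The tangent field of a transversely oriented taut foliation on a closed manifold other than $S^2\times S^1$ is homotopic to a universally tight contact structure [Bo], [KR].
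- **(C2)** Two Stein structures on one $4$-manifold with different first Chern classes induce non-isotopic contact structures on the boundary [LM].
- **(C3)** Contact $(-1/s)$-surgery on a Legendrian knot is Legendrian surgery on a sequence of stabilized push-offs, whose rotation numbers can be chosen in $\Phi(s)$ ways [DG]. The solid torus glued in is universally tight only if all the stabilizations have the same sign [Hon].

### 5.2 An Euler class

**Lemma 5.4.** *If $p\ge2$, then $M(r)$ has a taut foliation and a universally tight contact structure $\eta$ whose Euler classes are Poincaré dual to $\pm(p-1)[K]$.*

*Proof.* The case $d=j=1$ of Proposition 3.1 presents $N$ as the exterior of a periodic orbit of a suspension flow on $M(0)$, with unstable framing $\mu$. Split open the weak unstable leaf of this orbit. We get a transversely oriented lamination $\Lambda\subset\operatorname{int}N$ with no compact leaf. Its complement in $M(0)$ is the product of an ideal bigon and a circle of slope $\mu$.

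This circle fibration extends over the filling solid torus of $M(r)$, with $K$ as a fibre of multiplicity $p$. So the complement of $\Lambda$ in $M(r)$ is

$$(P\times\mathbb R)/\big((\zeta,\theta)\sim(R\zeta,\theta+1)\big),$$

where $P$ is an open ideal $2p$-gon, the $p$-fold branched cover of the bigon, and $R$ is a deck transformation.

Choose an $R$-invariant function $f$ on $P$ that tends to $+\infty$ and $-\infty$ along alternate sides. Choose it so that its only critical point is the centre, near which $f=\operatorname{Re}\zeta^p$. The graphs $\theta=f+\text{const}$, together with $\Lambda$, form a transversely oriented foliation $\mathcal F$. This is Gabai's filling by monkey saddles (see [Cal, Chapter 4]). It has no compact leaf, so it is taut.

The direction of the suspension flow is tangent to $\Lambda$. On the two boundary leaves it is homotopic to $\partial_\theta$, since both cross the fibres of $N\to S^1$ positively. It therefore extends to a vector field on $M(r)$ that is nearly tangent to $\mathcal F$ in the thin ends of the cusps and equals $\partial_\theta$ on the rest of the complementary region.

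The projection of this field to $T\mathcal F$ vanishes only along $K$. There it is, on each leaf, the gradient of $f$, which has index $1-p$. This gives the Euler class of $\mathcal F$, and (C1) gives $\eta$. ∎

### 5.3 Positive slopes

For $r=1$, the structures in the next proof are those studied by Mark and Tosun [MT]. The lemma may be implicit in [CM, §§4–5].

**Lemma 5.5.**

1. *If $3<r<4$, the Euler classes of any two universally tight contact structures on $M(r)$ agree up to sign.*
2. *If $r\ge5$ is an integer, the two tight contact structures on $M(r)$ are conjugate.*

*Proof.* **A surgery diagram.** In Section 3 take $d=j=1$, and give $C_0$ the rational coefficient $-1/r$. The fibration by $z$ and Lemma 2.2(2) show that the result is $M(r)$.

Replace $C_0$ by two parallel copies in nearby fibres of $y$, with coefficients $-1$ and $-1/(r-1)$. A twist along the annulus between them shows that the manifold is unchanged. The fibration by $y$ now presents it as $W(\tau_a\tau_c,1)$ with one further surgery, on a copy of $c$.

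By Lemma 2.2(2) and (F3), $M(r)$ is therefore surgery on a link $D\cup c\subset S^3$. Here $D$ is the right-handed trefoil, with coefficient $-1$. The curve $c$ lies on its fibre surface and has coefficient $-1/(r-1)$ relative to that surface.

**The tight structures.** The fibre surface is a plumbing of two positive Hopf bands. So $D$ is the positively clasped Whitehead double of an unknot $c'$ with framing $-1$, and $c$ is a parallel copy of $c'$ for that framing.

Realize $c'$ as the Legendrian unknot with $tb=-1$, and $c$ as its push-off. Realize $D$ as the Legendrian Whitehead double of $c'$, which has $tb=1$. Stabilize $D$ once, so that $tb(D)=0$ and $\operatorname{rot}(D)=\pm1$.

Then $M(r)$ is obtained by Legendrian surgery on $D$ and contact $(-1/(r-1))$-surgery on $c$. By (C3), the latter is Legendrian surgery on knots $c_0,\dots,c_m$. Altogether we get $2\Phi(r-1)=2\Phi(r)$ Stein structures on one $4$-manifold. Their first Chern classes are given by the rotation numbers [Gom], so they are distinct. By (C2) and Theorem 5.2(1), their boundaries are all the tight contact structures on $M(r)$.

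**Item 1.** The Euler class of such a structure is dual to

$$\operatorname{rot}(D)[m_D]+\sum_i\operatorname{rot}(c_i)[m_i],$$

where $m_D$ and $m_i$ are the meridians. We have $[m_D]=0$, since $D$ has framing $-1$ and linking number zero with each $c_i$.

Let $V$ be the solid torus glued in along $c$. Its core generates $H_1(M(r))\neq0$, so it has infinite order in the torsion-free group $\pi_1(M(r))$. Hence a universally tight structure on $M(r)$ is universally tight on $V$. By (C3), the vector $(\operatorname{rot}(c_i))_i$ is then determined up to sign, and so is the Euler class.

**Item 2.** Here $\Phi(r)=1$. Let $J$ be one of the two Stein structures, with boundary $\xi$. Then $-J$ is a Stein structure with boundary $\bar\xi$. Since $\operatorname{rot}(D)\ne0$, we have $c_1(-J)=-c_1(J)\ne c_1(J)$. By (C2), $\xi$ and $\bar\xi$ are not isotopic, so they are the two tight structures. ∎

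## 6. The proof of Theorem 1.3

### 6.1 Existence

Suppose $q$ divides $p-1$. If $q=0$, use the suspension flow. Otherwise write $p=|q|k+1$ and apply Theorem 1.2.

Suppose instead that $q$ does not divide $p-1$, so that $p\ge2$. The structure $\eta$ of Lemma 5.4 has $e(\eta)\ne0$, because $[K]$ generates $\mathbb Z/q$. After changing the sign of $r$ if necessary, we are in one of two cases.

- **$3<r<4$.** By Lemma 5.5(1), every universally tight structure has Euler class $\pm e(\eta)$.
- **$r\in(-\infty,-4)\cup(-3,0)$.** The spin$^c$ structures of $\eta$ and $\bar\eta$ differ by $e(\eta)\neq0$, so $\eta$ and $\bar\eta$ are not isotopic. By Theorem 5.2(2), they are the only universally tight structures.

In both cases, no universally tight contact structure has zero Euler class. But the structure $\xi_+$ of a coorientable Anosov flow is universally tight, and the generating vector field is a nowhere zero section of it. So there is no such flow. This proves item 1.

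### 6.2 Uniqueness

We may assume $r\le-5$. Let $X$ and $X'$ be coorientable Anosov flows on $M(r)$, with associated pairs $\xi_\pm$ and $\xi'_\pm$.

The structures $\xi_-$ and $\xi'_-$ are positive and tight on $-M(r)=M(-r)$. By Lemma 5.5(2), they are isotopic after reversing, if necessary, the orientations of both $E^s$ and $E^u$ for $X'$. Whichever orientations are chosen, $\xi_+$ and $\xi'_+$ are isotopic by Theorem 5.2(2). By Theorem 5.3, $X$ and $X'$ are orbit equivalent. Taking $X'=X^r$ proves item 2.

### 6.3 End of the proof

Consider any Anosov flow on $M(r)$. Since $M(r)$ is orientable, $E^s$ and $E^u$ have the same first Stiefel–Whitney class $\omega$. Since it is parallelizable,

$$\omega^2=w_2(TM(r))=0.$$

Now $\omega^2$ is the Bockstein of $\omega$, so $\omega:\mathbb Z/q\to\mathbb Z/2$ lifts to $\mathbb Z/4$. If $\omega\neq0$, the lift is surjective, and $4$ divides $q$. This proves item 3. ∎

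*Proof of Corollary 1.5.* Here $|q|>p\ge2$, so $q$ does not divide $p-1$. Items 1 and 3 of Theorem 1.3 exclude Anosov flows, and Lemma 5.4 gives the foliation. ∎

## References

- [BC] J. Bowden, V. Colin, *On the finiteness of Anosov flows on 3-manifolds via contact geometry*, arXiv:2609.03700.
- [Bo] J. Bowden, *Approximating $C^0$-foliations by contact structures*, Geom. Funct. Anal. 26 (2016).
- [Cal] D. Calegari, *Foliations and the geometry of 3-manifolds*, Oxford Univ. Press, 2007.
- [CM] J. Conway, H. Min, *Classification of tight contact structures on surgeries on the figure-eight knot*, Geom. Topol. 24 (2020), 1457–1517. Numbering as in arXiv:1901.06066.
- [DG] F. Ding, H. Geiges, *A Legendrian surgery presentation of contact 3-manifolds*, Math. Proc. Cambridge Philos. Soc. 136 (2004).
- [DS] P. Dehornoy, M. Shannon, *Almost equivalence of suspension Anosov flows*, preprint.
- [ET] Y. Eliashberg, W. Thurston, *Confoliations*, Amer. Math. Soc., 1998.
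- [Fri] D. Fried, *Transitive Anosov flows and pseudo-Anosov maps*, Topology 22 (1983).
- [Gh] É. Ghys, *Flots d'Anosov sur les 3-variétés fibrées en cercles*, Ergodic Theory Dynam. Systems 4 (1984).
- [Gom] R. Gompf, *Handlebody construction of Stein surfaces*, Ann. of Math. 148 (1998).
- [Goo] S. Goodman, *Dehn surgery on Anosov flows*, Lecture Notes in Math. 1007, Springer, 1983.
- [Hon] K. Honda, *On the classification of tight contact structures I*, Geom. Topol. 4 (2000).
- [Hu] Y. Hu, *Euler class of taut foliations and Dehn filling*, Comm. Anal. Geom. 31 (2023).
- [KR] W. Kazez, R. Roberts, *$C^0$ approximations of foliations*, Geom. Topol. 21 (2017).
- [LM] P. Lisca, G. Matić, *Tight contact structures and Seiberg–Witten invariants*, Invent. Math. 129 (1997).
- [Mil] J. Milnor, *On the 3-dimensional Brieskorn manifolds $M(p,q,r)$*, Ann. of Math. Studies 84, 1975.
- [Mit] Y. Mitsumatsu, *Anosov flows and non-Stein symplectic manifolds*, Ann. Inst. Fourier 45 (1995).
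- [MT] T. Mark, B. Tosun, *Obstructing pseudoconvex embeddings and contractible Stein fillings for Brieskorn spheres*, Adv. Math. 335 (2018).
- [No] I. Nonino, *An infinite family of hyperbolic 3-manifolds without tight projectively Anosov flows*, arXiv:2411.08716.
- [Pen] R. Penner, *A construction of pseudo-Anosov homeomorphisms*, Trans. Amer. Math. Soc. 310 (1988).
- [Pl] J. Plante, *Anosov flows, transversely affine foliations, and a conjecture of Verjovsky*, J. London Math. Soc. 23 (1981).
- [Sha] M. Shannon, *Dehn surgeries and smooth structures on 3-dimensional transitive Anosov flows*, thesis, 2020.
- [Thu] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes.
- [Ts] C. C. Tsang, *Examples of Anosov flows with genus one Birkhoff sections*, arXiv:2402.00229.
- [Yu] B. Yu, *Anosov flows on Dehn surgeries on the figure-eight knot*, Duke Math. J. 172 (2023). Statements and numbering as in arXiv:2103.16348.
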